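\documentclass[reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Lem}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcS}{\mathcal{S}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sim}{Sim}
\DeclareMathOperator{\ov}{ov}

\begin{document}

\title{The similarity problem for Fourier algebras of locally compact groups}
\author{Claude}
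\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a locally compact group $G$, the similarity problem for the Fourier algebra asks whether every completely bounded representation $\pi: A(G)\to B(\mcH)$ is similar to a $*$-representation. Lee, Samei and Spronk showed that this is so when $L^1(G)$ has a quasi-central bounded approximate identity, i.e.\ when $G$ is QSIN. We prove it for every locally compact group. For infinite $G$, we also find the optimal bound on the similarity constant of a non-degenerate $\pi$: it is $\|\pi\|_{\cb}^2$ if $G$ is QSIN, and $\|\pi\|_{\cb}^3$ otherwise. Finally, we show that $A(G)$ is operator biflat if and only if $G$ is QSIN, which proves a conjecture of Crann and Tanko in a stronger form.
\end{abstract}

\maketitle

\section{Introduction}

Given a locally compact group $G$, let $A(G)$ be its Fourier algebra \cite{Eym64}. It is the predual of the group von Neumann algebra $\mcL(G)$, hence an operator space, and it is the convolution algebra of the dual quantum group $\hat{G}$. By the theorem of Day and Dixmier \cite{Day50,Dix50}, uniformly bounded representations of amenable groups are unitarizable. Since $\hat{G}$ is always amenable, one expects that for every completely bounded homomorphism $\pi: A(G)\to B(\mcH)$, there is an invertible $S\in B(\mcH)$ such that
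\begin{equation}\label{problem}
A(G)\to B(\mcH): u\mapsto S\pi(u)S^{-1}
\end{equation}
is a $*$-representation. Deciding this is the \emph{similarity problem for Fourier algebras}, which is usually attributed to Effros--Ruan and to Spronk (see \cite{BS10,LSS16}). Complete boundedness cannot be weakened to boundedness \cite{CS13}.

The averaging argument of Day and Dixmier does not apply directly, because the corepresentation attached to $\pi$ is not obviously invertible. Brannan and Samei isolated this difficulty and overcame it for groups with small invariant neighbourhoods \cite{BS10}. Lee, Samei and Spronk \cite{LSS16} then obtained the bound $\|S\|\|S^{-1}\|\le \|\pi\|_{\cb}^2$ for QSIN groups, a class that includes all amenable and all discrete groups. A connected group is QSIN only if it is amenable \cite{LR84}, and as far as we know the problem has remained open for groups such as $SL_2(\mathbb{R})$. The corresponding question for locally compact quantum groups was studied in \cite{BDS13}. It has a negative answer in general \cite{BY19,KY26}, and we do not pursue it here.

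We solve the similarity problem for all locally compact groups (see Theorem \ref{main1}), and we determine the best possible estimate. Write $\Phi_G(t)$ for the supremum, over the non-degenerate $\pi$ with $\|\pi\|_{\cb}\le t$, of the infimum of $\|S\|\|S^{-1}\|$ in \eqref{problem}. For infinite $G$ and $t\ge 1$, we prove that
$$\Phi_G(t)=\begin{cases} t^2 & \text{if $G$ is QSIN,}\\ t^3 & \text{otherwise}\end{cases}$$
(see Theorem \ref{main2}). In particular, the similarity degree of $A(G)$, in the sense of Pisier \cite{Pi99}, is at most $2$ exactly when $G$ is QSIN, and it equals $3$ for every connected non-amenable group.

Our main device is Fell's absorption principle, which is also used in De Ro's proof of the equivariant Eilenberg--Watts theorems \cite{DR25}. There, an argument for compact quantum groups breaks down in general because it calls for a representation that is not available. It is repaired by tensoring on one more copy of the regular representation, applying Fell's absorption principle, and removing the extra leg at the end. For us, the obstacle is the conjugation representation on $L^2(G)$, which has almost invariant vectors concentrated near the identity only if $G$ is QSIN. We absorb it into an extra leg and then remove that leg (see Proposition \ref{threewords}). This costs one more factor $\|\pi\|_{\cb}$, and our lower bound shows that the cost is unavoidable.

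The lower bound rests on a criterion for the QSIN property in terms of states on $\mcL(G)$ (see Proposition \ref{criterion}), which also answers a homological question. It is known that $A(G)$ is operator biflat, with constant $1$, when $G$ is QSIN \cite{RX97,ARS04}, and it was asked in \cite{ARS04} whether $A(G)$ is always operator biflat. Crann and Tanko \cite{CT17} found groups for which biflatness with constant $1$ fails, and conjectured that it characterizes the QSIN groups. In the last section, we prove that biflatness with any constant already forces $G$ to be QSIN (see Theorem \ref{main3}).

\section{Preliminaries}

Throughout, $G$ is a locally compact group with unit $e$, a fixed left Haar measure and modular function $\Delta$. No countability assumptions are made. The measure of a set $E$ is written $|E|$, and a \emph{neighbourhood} is a neighbourhood of $e$. Group representations are unitary and strongly continuous. Inner products are linear in the second variable. We view a vector $\xi\in\mcH$ as an operator $\C\to\mcH$, so that $\xi^*=\langle \xi,-\rangle$. We identify $L^2(G)\otimes\mcK=L^2(G,\mcK)$, and $M_F$ denotes multiplication by a function $F$.

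\subsection{Regular representations}

The left regular, right regular and conjugation representations on $L^2(G)$ are
$$(\lambda_g\xi)(s)=\xi(g^{-1}s),\qquad (\rho_g\xi)(s)=\Delta(g)^{1/2}\xi(sg),\qquad \gamma_g=\lambda_g\rho_g=\rho_g\lambda_g.$$
We put $\mcL(G)=\lambda(G)''$ and $\beta_g=\Ad(\lambda_g)\in\operatorname{Aut}(\mcL(G))$. A representation is said to be \emph{of regular type} if it is equivalent to a multiple of $\lambda$. For instance, $\rho$ is of regular type. The next statement is checked by evaluating both sides at a point.

\begin{Prop}[Fell's absorption principle]\label{Fell}
Let $\sigma$ be a representation on $\mcK$, and define a unitary on $L^2(G,\mcK)$ by $(Z_\sigma\Xi)(s)=\sigma_s^{-1}\Xi(s)$. Then $Z_\sigma(\lambda_g\otimes\sigma_g)=(\lambda_g\otimes 1)Z_\sigma$. In particular, $\lambda\otimes\sigma$ is of regular type.
\end{Prop}

\subsection{The Fourier algebra}

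We use the following facts from \cite{Eym64}. The algebra $A(G)=\mcL(G)_*$ consists of the functions $g\mapsto\langle\eta,\lambda_g\xi\rangle$. It has spectrum $G$, is uniformly dense in $C_0(G)$, and is an ideal in the Fourier--Stieltjes algebra $B(G)=C^*(G)^*$. It is stable under inversion and under complex conjugation, which is its involution, and translations act continuously on it. The ideal $A_c(G)$ of compactly supported elements is dense, and it contains partitions of unity subordinate to any finite open cover of a compact set. We identify positive elements of $\mcL(G)_*$ with positive definite functions in $A(G)$.

The space $M_{m,n}(A(G))$ is normed as the space of normal completely bounded maps $\mcL(G)\to M_{m,n}$. By the factorization theorem for such maps (see \cite{ER00}), $F\in M_{m,n}(A(G))$ has norm at most $1$ if and only if
\begin{equation}\label{ball}
F(g)=\alpha_0\sigma_g\alpha_1
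\end{equation}
for a representation $\sigma$ of regular type and contractions $\alpha_0,\alpha_1$. The opposite operator space structure is carried to this one by inversion, so our results do not depend on the convention. The translations $u\mapsto u(g\,\cdot)$ are completely isometric automorphisms.

The following notion is an instance of Pisier's notion of length \cite{Pi99}.

\begin{Def}
A \emph{word of length $k$} is a function $F:G\to M_n$ of the form
$$F(g)=\alpha_0\,\sigma_1(g)\,\alpha_1\cdots\sigma_k(g)\,\alpha_k,$$
where the $\sigma_j$ are representations of regular type and the $\alpha_j$ are operators of finite rank. Its \emph{weight} is $\prod_j\|\alpha_j\|$.
\end{Def}

\begin{Lem}\label{words}
A word $F$ of length $k$ and weight $r$ lies in $M_n(A(G))$, and $\|\pi^{(n)}(F)\|\le r\|\pi\|_{\cb}^k$ for every completely bounded homomorphism $\pi:A(G)\to B(\mcH)$.
\end{Lem}
\begin{proof}
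We may assume that the $\alpha_j$ are contractions. Factor each of $\alpha_1,\dots,\alpha_{k-1}$ into two contractions through a finite-dimensional Hilbert space. Then $F$ is a product of $k$ rectangular matrices of the form \eqref{ball}.
\end{proof}

\subsection{Similarity constants}

Given a homomorphism $\pi$ from a $*$-algebra to $B(\mcH)$, let $\Sim(\pi)\in[1,\infty]$ be the infimum of $\|S\|\|S^{-1}\|$ over all invertible $S$ for which $S\pi(-)S^{-1}$ is a $*$-representation. Thus
$$\Phi_G(t)=\sup\{\Sim(\pi)\mid \pi:A(G)\to B(\mcH)\text{ non-degenerate},\ \|\pi\|_{\cb}\le t\}.$$
A $*$-representation of $A(G)$ is contractive for the uniform norm, so that
\begin{equation}\label{trivialbound}
\|\pi(u)\|\le \Sim(\pi)\|u\|_\infty,\qquad u\in A(G).
\end{equation}
We will use Haagerup's theorem \cite{Ha83}: a non-degenerate completely bounded homomorphism $\theta$ from a $C^*$-algebra to $B(\mcH)$ satisfies $\Sim(\theta)=\|\theta\|_{\cb}$.

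\subsection{QSIN groups}

The group $G$ is \emph{QSIN} if $L^1(G)$ has a bounded approximate identity $(f_i)$ such that $\|\delta_g*f_i-f_i*\delta_g\|_1\to0$ for all $g\in G$. By \cite[Theorem 2.6]{St04}, the $f_i$ can then be taken to be probability densities with supports shrinking to $e$, and the convergence can be made uniform on compact sets. Passing to square roots, we obtain:

\begin{Prop}\label{QSIN}
Let $G$ be QSIN, let $E\subseteq G$ be compact and let $\eps>0$. Every neighbourhood contains the support of a unit vector $\kappa\in L^2(G)$ with $\|\gamma_g\kappa-\kappa\|\le\eps$ for all $g\in E$.
\end{Prop}

\subsection{States on the group von Neumann algebra}\label{standard}

The algebra $\mcL(G)\otimes M_n$ is in standard form \cite{Ha75} on $L^2(G,M_n)$, where $M_n$ has the Hilbert--Schmidt norm. The conjugation and the self-dual cone are
$$(JX)(s)=\Delta(s)^{-1/2}X(s^{-1})^*,\qquad \mcP_n=\overline{\{f*Jf\mid f\in C_c(G,M_n)\}}.$$
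Every normal positive functional $\omega$ is the vector functional of a unique $\omega^{1/2}\in\mcP_n$, and the Powers--St{\o}rmer inequality $\|\omega_1^{1/2}-\omega_2^{1/2}\|^2\le\|\omega_1-\omega_2\|$ holds. If $JX=X$, then $X=X_+-X_-$ for orthogonal vectors $X_\pm\in\mcP_n$. These have orthogonal supports, so $X_++X_-$ has the same vector functional as $X$. For $n=1$ we have $J\lambda_gJ=\rho_g$, and hence $(\omega\circ\beta_g)^{1/2}=\gamma_g^{-1}\omega^{1/2}$.

For $\Xi\in L^2(G,\mcK)$, put $\omega_\Xi(x)=\langle\Xi,(x\otimes1)\Xi\rangle$ for $x\in\mcL(G)$. Given a neighbourhood $V$, let $\mcS_V$ be the convex set of all states $\omega_\Xi$, where $\mcK$ is arbitrary and $\Xi$ is a unit vector vanishing outside $V$. If $\phi(s)=\langle\eta,\sigma_s\eta\rangle$, then Proposition \ref{Fell} gives
\begin{equation}\label{twist}
\omega_\Xi\,\phi=\omega_{\Xi'},\qquad \Xi'(h)=\Xi(h)\otimes\sigma_h^{-1}\eta.
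\end{equation}
In particular, $\mcS_V$ is stable under multiplication by continuous positive definite functions $\phi$ with $\phi(e)=1$.

Finally, the \emph{overlap} of two states on $\mcL(G)$, not necessarily normal, is
\begin{equation}\label{overlap}
\ov(\omega_1,\omega_2):=1-\tfrac12\|\omega_1-\omega_2\|=\inf\{\omega_1(q)+\omega_2(1-q)\mid q\in\mcL(G)\text{ a projection}\}.
\end{equation}

\section{Similarity theorem - upper bounds}

Throughout this section, $\pi:A(G)\to B(\mcH)$ is a non-zero completely bounded homomorphism and $t:=\|\pi\|_{\cb}$. We first show that $\pi$ is continuous for the uniform norm on functions supported in a fixed compact set. After that, it will be enough to approximate functions uniformly by words.

\subsection{Conjugation near the identity}

Every locally compact group satisfies a local version of Proposition \ref{QSIN}.

\begin{Lem}\label{local}
For every $\eps>0$, there is a symmetric neighbourhood $U$ with the following property. Every neighbourhood $V$ contains the support of some $\kappa\in A_c(G)$ with $\|\kappa\|_2=1$ and $\|\gamma_h\kappa-\kappa\|_2\le\eps$ for all $h\in U$.
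\end{Lem}
\begin{proof}
It suffices to find $\kappa$ in $L^2(G)$, since convolving with an approximate identity in $C_c(G)$ then produces a nearby element of $A_c(G)$ with slightly larger support.

By Iwasawa's local splitting theorem (see \cite{HM08}), there are a compact group $K$, a Lie group $L$ and a continuous open homomorphism $K\times L\to G$ with discrete kernel. This is a local isomorphism. Our assertion only involves conjugation by small elements on small neighbourhoods, so we may assume that $G=K\times L$. Taking tensor products, we can treat the two factors separately.

On $K$, take normalized indicator functions of small conjugation-invariant neighbourhoods. On $L$, fix a Euclidean norm on the Lie algebra, with balls $B_r$, and let $\kappa_r$ be the normalized indicator function of $\exp(B_r)$. If $\|\Ad(h)^{\pm1}\|\le1+\delta$, then $\gamma_h\kappa_r$ is the normalized indicator function of a set between $\exp(B_{r/(1+\delta)})$ and $\exp(B_{r(1+\delta)})$. Therefore
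$$\langle\kappa_r,\gamma_h\kappa_r\rangle\ge\frac{|\exp(B_{r/(1+\delta)})|}{|\exp(B_{r(1+\delta)})|}\longrightarrow(1+\delta)^{-2\dim L}\qquad(r\to0).$$
These $h$ form a neighbourhood, and it remains to take $\delta$ small.
\end{proof}

\subsection{From words of length two to local bounds}

For $\kappa\in L^2(G)$ and $P\in B(L^2(G))$, we write
$$w(g):=\kappa^*\gamma_g\kappa,\qquad w_P(g):=\kappa^*\rho_gP\lambda_g\kappa.$$

\begin{Lem}\label{Riemann}
If $F,\kappa\in A_c(G)$, then $Fw$ is a limit in $A(G)$ of functions $Fw_P$, with $P$ a projection of finite rank.
\end{Lem}
\begin{proof}
For $s\in G$, put
$$k_s(g)=\kappa(g^{-1}s),\qquad l_s(g)=F(g)\Delta(g)^{-1/2}\overline{\kappa(sg^{-1})}.$$
On $\supp F$, the function $\Delta^{-1/2}$ agrees with $\int_{\mathbb{R}}f(r)\Delta^{ir}\,dr\in B(G)$ for a suitable Schwartz function $f$. Hence $s\mapsto k_s$ and $s\mapsto l_s$ are continuous maps $G\to A(G)$, and $l_s=0$ for $s$ outside a compact set $D$. Evaluating at points, we see that $Fw=\int_Dl_sk_s\,ds$ in $A(G)$.

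Partition $D$ into finitely many Borel sets $D_j$ on each of which $s\mapsto k_s$ oscillates by at most $\delta$, and discard the null sets. Let $P$ be the projection onto the span of the functions $1_{D_j}$. Then
$$Fw_P=\sum_j\frac1{|D_j|}\int_{D_j}l_s\,ds\int_{D_j}k_s\,ds,$$
so that $\|Fw-Fw_P\|_{A(G)}\le\delta\int_D\|l_s\|_{A(G)}\,ds$.
\end{proof}

The factorization in the next proof is a local form of the one behind the estimate of \cite{LSS16}.

\begin{Prop}\label{localbound}
For every compact $E\subseteq G$, there is a constant $C_E$ such that $\|\pi(F)\|\le C_E\|F\|_\infty$ for all $F\in A(G)$ supported in $E$.
\end{Prop}
\begin{proof}
Let $U$ be given by Lemma \ref{local} for $\eps=1/(8t)$. Choose compact neighbourhoods $C$ and $V_0$ with $V_0C\subseteq U$ and $|V_0C|\le4|C|$, and put
$$\xi_1=|C|^{-1/2}1_{V_0C},\qquad\xi_2=|C|^{-1/2}1_C,\qquad u(g)=\langle\xi_1,\lambda_g\xi_2\rangle.$$
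Then $u=1$ on $V_0$. Let $\kappa$ be as in Lemma \ref{local}, for some neighbourhood $V$. By Proposition \ref{Fell},
$$(uw)(g)=\langle Z_\gamma(\xi_1\otimes\kappa),(\lambda_g\otimes1)Z_\gamma(\xi_2\otimes\kappa)\rangle.$$
Since $\xi_i$ is supported in $U$, we have $\|Z_\gamma(\xi_i\otimes\kappa)-\xi_i\otimes\kappa\|\le\eps\|\xi_i\|$. It follows that
$$\|uw-u\|_{A(G)}\le2\eps\|\xi_1\|\|\xi_2\|\le 1/(2t).$$
Now let $F\in A(G)$ be supported in $V_0$. Then $F=Fw-F(uw-u)$, and therefore
\begin{equation}\label{Neumann}
\|\pi(F)\|\le2\|\pi(Fw)\|.
\end{equation}

Write $F(g)=\langle a,\lambda_gb\rangle$, and define $\kappa'\in L^2(G,L^2(G))$ by $\kappa'(s)=\kappa(s)(b-\lambda_sb)$. The function $(1\otimes a^*)(\lambda_g\otimes\lambda_g)\kappa'$ takes the value $\kappa(g^{-1}s)(F(g)-F(s))$ at $s$. Thus, for a projection $P$ of finite rank,
$$F(g)w_P(g)=\kappa^*\rho_g\,(PM_F)\,\lambda_g\kappa+\kappa^*\rho_g\,(P\otimes a^*)\,(\lambda_g\otimes\lambda_g)\kappa'.$$
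By Proposition \ref{Fell}, both terms are words of length two. Lemmas \ref{words} and \ref{Riemann} now give
$$\|\pi(Fw)\|\le t^2\Big(\|F\|_\infty+\|a\|\sup_{s\in V}\|b-\lambda_sb\|\Big).$$
We combine this with \eqref{Neumann} and let $V$ shrink, to find $\|\pi(F)\|\le2t^2\|F\|_\infty$.

The neighbourhood $V_0$ depends only on $t$. Composing $\pi$ with translations, we obtain the same estimate for functions supported in any translate $gV_0$. A partition of unity in $A(G)$ finishes the proof.
\end{proof}

\subsection{Absorbing the conjugation representation}

\begin{Prop}\label{threewords}
Let $F\in C_c(G,M_n)$ with $\|F\|_\infty\le1$, let $N$ be a compact neighbourhood and put $E=(\supp F)N$. Then $F$ is a uniform limit of words of length three and weight at most $1$ that vanish outside $E$. If $G$ is QSIN, the same holds with words of length two.
\end{Prop}
\begin{proof}
Fix $\eps>0$ and let $U$ be given by Lemma \ref{local}. We make three choices, in the following order.
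\begin{enumerate}
\item Since $E$ is compact, there is a unit vector $\zeta\in C_c(G)$ with $g^{-1}(\supp\zeta)^{-1}g\subseteq U$ for all $g\in E$.
\item The operator-valued function $s\mapsto\rho_s^{-1}\zeta\otimes F(s)$ is norm continuous with compact support. Hence there is a symmetric neighbourhood $V\subseteq N$ such that
$$\|\rho_s^{-1}\zeta\otimes F(s)-\rho_g^{-1}\zeta\otimes F(g)\|\le\eps\quad\text{whenever } s\in gV.$$
\item We take $\kappa$ supported in $V$ as in Lemma \ref{local}.
\end{enumerate}

We work on $L^2(G)\otimes L^2(G)\otimes\C^n$, where the second leg is the auxiliary one. Define contractions
\begin{align*}
\alpha_2&:L^2(G,\C^n)\to L^2(G,L^2(G)\otimes\C^n), & (\alpha_2\Xi)(s)&=\rho_s^{-1}\zeta\otimes F(s)\Xi(s),\\
\alpha_1&:L^2(G)\otimes L^2(G)\otimes\C^n\to L^2(G)\otimes\C^n, & \alpha_1&=(\kappa^*\otimes1\otimes1)(Z_\gamma)_{21}.
\end{align*}
In $(Z_\gamma)_{21}$, the variable is read off the second leg and $\gamma$ acts on the first leg. Put
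$$F'(g):=(\zeta^*\otimes1)(\rho_g\otimes1)\,\alpha_1\,(\rho_g\otimes1\otimes1)\,\alpha_2\,(\lambda_g\otimes1)(\kappa\otimes1).$$

Let $v\in\C^n$ be a unit vector. The function $\lambda_g\kappa$ is supported in $gV$. If $g\notin E$, then $gV$ does not meet $\supp F$, so that $\alpha_2(\lambda_g\kappa\otimes v)=0$ and $F'(g)=F(g)=0$. If $g\in E$, then (2) gives
$$\|\alpha_2(\lambda_g\kappa\otimes v)-\lambda_g\kappa\otimes\rho_g^{-1}\zeta\otimes F(g)v\|\le\eps.$$
Applying $\rho_g$ in the first leg turns the second vector into $\gamma_g\kappa\otimes\rho_g^{-1}\zeta\otimes F(g)v$. As a function of the variable $r$ in the second leg, $(Z_\gamma)_{21}(\gamma_g\kappa\otimes\rho_g^{-1}\zeta)$ equals
$$r\mapsto(\rho_g^{-1}\zeta)(r)\,\gamma_{r^{-1}g}\kappa.$$
It is supported in $(\supp\zeta)g$, and on this set $r^{-1}g\in U$ by (1). By (3), we conclude that
$$\|(Z_\gamma)_{21}(\gamma_g\kappa\otimes\rho_g^{-1}\zeta)-\kappa\otimes\rho_g^{-1}\zeta\|\le\eps.$$
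The remaining operators send $\kappa\otimes\rho_g^{-1}\zeta\otimes F(g)v$ to $F(g)v$. Hence $\|F'-F\|_\infty\le2\eps$.

To obtain a word, replace $\alpha_j$ by $P_j\alpha_j$ for projections $P_1,P_2$ of finite rank. The vectors on which $\alpha_1$ and $\alpha_2$ act form compact sets as $g$ runs over $E$ and $v$ over the unit ball. We can therefore choose the $P_j$ so that $F'$ changes by at most $\eps$, and the new function still vanishes outside $E$.

If $G$ is QSIN, the auxiliary leg is not needed. Choose a symmetric $V\subseteq N$ with $\|F(s)-F(g)\|\le\eps$ for $s\in gV$, and take $\kappa$ supported in $V$ as in Proposition \ref{QSIN}. The function
$$g\mapsto(\kappa^*\otimes1)(\rho_g\otimes1)M_F(\lambda_g\otimes1)(\kappa\otimes1)$$
vanishes outside $E$, and on $E$ it is within $\eps$ of $\langle\kappa,\gamma_g\kappa\rangle F(g)$, hence within $2\eps$ of $F(g)$. We truncate $M_F$ as before.
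\end{proof}

\subsection{Similarity theorem}

We can now solve the similarity problem.

\begin{Theorem}[Similarity theorem I]\label{main1}
Let $G$ be a locally compact group. Every completely bounded homomorphism $\pi:A(G)\to B(\mcH)$ extends to a homomorphism $\tilde\pi:C_0(G)\to B(\mcH)$ with $\|\tilde\pi\|_{\cb}\le\|\pi\|_{\cb}^3$, and is similar to a $*$-representation. If $\pi$ is non-degenerate, then $\Sim(\pi)\le\|\pi\|_{\cb}^3$. If $G$ is QSIN, the exponent $3$ can be replaced by $2$.
\end{Theorem}
\begin{proof}
Let $F\in M_n(A_c(G))$ with $\|F\|_\infty\le1$, and let $E$ be as in Proposition \ref{threewords}. Given $\eps>0$, that proposition provides a word $F'$ of length three and weight at most $1$, vanishing outside $E$, with $\|F-F'\|_\infty\le\eps$. Applying Lemma \ref{words} to $F'$ and Proposition \ref{localbound} to the entries of $F-F'$, we get
$$\|\pi^{(n)}(F)\|\le t^3+n^2C_E\,\eps.$$
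Thus $\|\pi^{(n)}(F)\|\le t^3$. For QSIN groups, the same argument gives $t^2$.

Since $A_c(G)$ is dense both in $C_0(G)$ and in $A(G)$, we obtain the extension $\tilde\pi$. If $\pi$ is non-degenerate, Haagerup's theorem gives $\Sim(\pi)\le\|\tilde\pi\|_{\cb}$. In general, we apply that theorem to the unital extension of $\tilde\pi$ to the unitization of $C_0(G)$, which is again completely bounded.
\end{proof}

\section{Similarity theorem - lower bounds}

In this section, we show that the exponents in Theorem \ref{main1} are optimal. Let $\mcB_1$ be the closed unit ball of $B(G)$. Let $\mcB_2\supseteq\mcB_1$ be the set of functions
\begin{equation}\label{B2}
F(h)=\langle\eta,\sigma_1(h)\,\alpha\,\sigma_2(h)\xi\rangle,
\end{equation}
where $\sigma_1,\sigma_2$ are arbitrary representations, $\xi,\eta$ are unit vectors and $\alpha$ is a contraction. The main step is to show that $\mcB_2$ is not norming for $L^1(G)$ unless $G$ is QSIN.

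\subsection{From states to approximate identities}

The first lemma says that passing to the standard cone does not spread out the support of a vector by much. Its proof is the usual contraction argument for noncommutative Dirichlet forms \cite{DL92,Ci97}.

\begin{Lem}\label{localization}
For every neighbourhood $U$ and every $\eps>0$, there is a neighbourhood $V$ such that $\|1_{G\setminus U}\,\omega^{1/2}\|_2\le\eps$ for all $\omega\in\mcS_V$.
\end{Lem}
\begin{proof}
Choose a real-valued continuous positive definite function $\psi$, supported in $U$, with $\psi(e)=1$. We claim that for all $\Xi\in L^2(G,\mcK)$,
\begin{equation}\label{contraction}
\int(1-\psi)\,|\omega_\Xi^{1/2}|^2\le2\int(1-\psi)\,\|\Xi\|^2.
\end{equation}
Given this, any $V$ on which $2(1-\psi)\le\eps^2$ will do.

We first check that $M_\psi\mcP_n\subseteq\mcP_n$. Write $\psi(s)=\langle a,\sigma_sa\rangle$ and put $\psi_i(s)=\langle a,\sigma_se_i\rangle$ for an orthonormal basis $(e_i)$. Then $\psi(s)=\sum_i\psi_i(r)\overline{\psi_i(s^{-1}r)}$, uniformly on compact sets by Dini's theorem and the Cauchy--Schwarz inequality. For $f\in C_c(G,M_n)$, we have
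$$(f*Jf)(s)=\int\Delta(r^{-1}s)^{-1/2}f(r)f(s^{-1}r)^*\,dr.$$
Hence $\psi\cdot(f*Jf)=\sum_i(\psi_if)*J(\psi_if)$ in $L^2(G,M_n)$, and this sum lies in $\mcP_n$.

By the Powers--St{\o}rmer inequality, it suffices to prove \eqref{contraction} for $\mcK=\C^n$. Write $\Xi=(\Xi_1,\dots,\Xi_n)$. Let $X\in L^2(G,M_{n+1})$ have first row $(0,\Xi_1,\dots,\Xi_n)$, first column $(0,J\Xi_1,\dots,J\Xi_n)$, and zeros elsewhere. Then $JX=X$. The vector functional of $X$ is the direct sum of $\omega_\Xi$ on the upper left corner and a functional on the complementary corner. Consequently, $Y:=X_++X_-$ is block diagonal, with upper left entry $\omega_\Xi^{1/2}$. Moreover, $\|Y\|=\|X\|$ and
$$\langle Y,M_\psi Y\rangle-\langle X,M_\psi X\rangle=4\langle X_+,M_\psi X_-\rangle\ge0$$
by self-duality of the cone. Since $1-\psi$ is non-negative and symmetric, we find
$$\int(1-\psi)|\omega_\Xi^{1/2}|^2\le\int(1-\psi)\|Y\|^2\le\int(1-\psi)\|X\|^2=2\int(1-\psi)\|\Xi\|^2.\qedhere$$
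\end{proof}

\begin{Prop}\label{criterion}
Suppose that there is $c>0$ with the following property. For every neighbourhood $V$ and every finitely supported probability measure $p$ on $G$, there are a state $\omega_1$ on $\mcL(G)$ and a state $\omega_2$ in the weak$^*$-closure of $\mcS_V$ such that
\begin{equation}\label{hypothesis}
\sum_gp(g)\,\ov(\omega_1\circ\beta_g,\omega_2)\ge c.
\end{equation}
Then $G$ is QSIN.
\end{Prop}
\begin{proof}
We first pass to normal states. Consider the tuples $(\omega_1\circ\beta_g-\omega_2)_{g\in\supp p}$ with $\omega_1$ a normal state and $\omega_2\in\mcS_V$. They form a convex subset of $\bigoplus_{g}A(G)$, which we norm by $\sum_gp(g)\|\cdot\|$. By \eqref{hypothesis}, its weak$^*$-closure in the bidual contains an element of norm at most $2-2c$. By the Hahn--Banach theorem, the set itself has distance at most $2-2c$ from $0$. After halving $c$, we may thus assume that $\omega_1$ is normal and $\omega_2\in\mcS_V$.

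Put $\xi_i=\omega_i^{1/2}$ and $\gamma(p)=\sum_gp(g)\gamma_g$. The Powers--St{\o}rmer inequality gives
$$\langle\xi_1,\gamma_g\xi_2\rangle=1-\tfrac12\|\gamma_g^{-1}\xi_1-\xi_2\|^2\ge\ov(\omega_1\circ\beta_g,\omega_2),$$
so that $\|\gamma(p)\xi_2\|\ge c$. Since $V$ is arbitrary, Lemma \ref{localization} shows that
$$\nu(p):=\inf_U\|\gamma(p)M_{1_U}\|\ge c,$$
where $U$ runs over the open neighbourhoods. As $\gamma_g$ maps $L^2(U)$ onto $L^2(gUg^{-1})$, we have $\nu(p*p')\le\nu(p)\nu(p')$. Hence $\nu(p)^n\ge\nu(p^{*n})\ge c$ for all $n$, and therefore $\nu(p)=1$.

Take $p$ to be uniform on a finite set containing $e$. For a unit vector $\xi$,
$$\|\gamma(p)\xi\|^2=1-\tfrac12\sum_{g,h}p(g)p(h)\|\gamma_g\xi-\gamma_h\xi\|^2.$$
So every neighbourhood supports unit vectors $\xi$ for which $\|\gamma_g\xi-\xi\|$ is arbitrarily small for all $g\in\supp p$. The probability density $f=|\xi|^2$ satisfies $\|\delta_g*f-f*\delta_g\|_1\le2\|\gamma_g\xi-\xi\|$. These densities form the required approximate identity.
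\end{proof}

\subsection{From factorizations to states}

The next lemma produces a function of roughly prescribed modulus whose vector functional is dominated by a state in $\mcS_V$. We use random signs followed by a truncation, as in the theorem of de Leeuw, Kahane and Katznelson \cite{dLKK77}.

\begin{Lem}\label{signs}
Let $a,\zeta\in C_c(G)$ be non-negative unit vectors in $L^2(G)$ with $\|\zeta^2*a^2-a^2\|_1<1/5$. Then there is $b\in L^2(G)$ with $\omega_b\le49\,\omega_\zeta$ and $\int a|b|\ge1/4$.
\end{Lem}
\begin{proof}
We have $\zeta^2*a^2=\int a(h)^2(\rho_h^{-1}\zeta)^2\,dh$ in $L^1(G)$. Hence there is a finite convex combination $f=\sum_kc_k^2(\rho_{h_k}^{-1}\zeta)^2$, with $c_k\ge0$, such that $\|f-a^2\|_1\le1/5$. It satisfies
$$\int a\sqrt f\ge\int\min(a^2,f)\ge\tfrac9{10}.$$
Let $(\epsilon_k)$ be independent uniform random signs and put $x=\sum_k\epsilon_kc_k\rho_{h_k}^{-1}\in\mcL(G)'$. Khintchine's inequality gives $\E|(x\zeta)(s)|\ge\sqrt{f(s)/3}$, so that $\E\int a|x\zeta|>1/2$.

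Expanding $(x^*x)^2$ and using that the $\rho_{h_k}$ are unitary, we see that $\E\langle\zeta,|x|^4\zeta\rangle\le\E(\sum_k\epsilon_kc_k)^4\le3$. Put $x'=x\,1_{[0,7]}(|x|)\in\mcL(G)'$. Then
$$\E\|(x-x')\zeta\|^2\le\tfrac1{49}\E\langle\zeta,|x|^4\zeta\rangle\le\tfrac3{49}<\tfrac1{16}.$$
Thus $\E\int a|x'\zeta|>1/4$, and $b=x'\zeta$ satisfies $\int a|b|\ge1/4$ for some choice of signs. Finally, $\omega_b\le49\,\omega_\zeta$ because $x'\in\mcL(G)'$ and $\|x'\|\le7$.
\end{proof}

\begin{Prop}\label{notnorming}
Let $d=3$ if $G$ is not QSIN, and let $d=2$ if $G$ is infinite and QSIN. For every $\eps>0$, there is a compactly supported $\mu\in L^1(G)$ with $\|\mu\|_1=1$ and $|\int F\mu|\le\eps$ for all $F\in\mcB_{d-1}$.
\end{Prop}
\begin{proof}
If the statement fails for $d=2$, then the norms of $L^1(G)$ and $C^*(G)$ are equivalent. But $L^1(G)$ is weakly sequentially complete, whereas an infinite-dimensional $C^*$-algebra contains $c_0$. So $G$ is finite, a contradiction.

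Suppose that the statement fails for $d=3$ and some $\eps>0$. We verify the hypothesis of Proposition \ref{criterion}, which is again a contradiction. Fix $V$ and $p$. In what follows, $g$ runs over $\supp p$.

Choose a non-negative unit vector $a\in C_c(G)$ whose translates $a_g:=\lambda_g^{-1}a$ have disjoint supports. Then choose a non-negative unit vector $\zeta\in C_c(G)$ with support so small that it lies in $V$ and that Lemma \ref{signs} applies to every pair $(a_g,\zeta)$. Let $b_g$ be the resulting functions, and put
$$\mu=\sum_gp(g)\,a_g\overline{b_g}.$$
Then $\|\mu\|_1\ge1/4$. By assumption, there is a function $F$ as in \eqref{B2} with $|\int F\mu|\ge\eps/4$. Define
$$\Xi(h)=a(h)\sigma_2(h)\xi,\qquad\Xi_g(h)=a_g(h)\sigma_2(h)\xi,\qquad\Theta_g(h)=b_g(h)\sigma_1(h)^{-1}\eta,$$
so that
$$I_g:=\int Fa_g\overline{b_g}=\langle\Theta_g,(1\otimes\alpha)\Xi_g\rangle.$$

Put $\phi(s)=\langle\eta,\sigma_1(s)\eta\rangle$, and consider the states $\omega_1=\omega_\Xi$ and $\omega_2=\omega_\zeta\,\phi\in\mcS_V$. Neither depends on $g$. Since $\Xi_g=(\lambda_g^{-1}\otimes\sigma_2(g)^{-1})\Xi$, we have $\omega_{\Xi_g}=\omega_1\circ\beta_g$. By \eqref{twist}, we have $\omega_{\Theta_g}=\omega_{b_g}\phi\le49\,\omega_2$. A projection $q\in\mcL(G)$ commutes with $1\otimes\alpha$, and hence
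$$|I_g|\le\|\Theta_g\|\,\|(q\otimes1)\Xi_g\|+\|((1-q)\otimes1)\Theta_g\|\le7\,\omega_1(\beta_g(q))^{1/2}+7\,\omega_2(1-q)^{1/2}.$$
By \eqref{overlap}, this gives $|I_g|^2\le98\,\ov(\omega_1\circ\beta_g,\omega_2)$. We conclude that
$$\sum_gp(g)\,\ov(\omega_1\circ\beta_g,\omega_2)\ge\frac1{98}\Big(\sum_gp(g)|I_g|\Big)^2\ge\frac{\eps^2}{1568},$$
and the right hand side is independent of $V$ and $p$.
\end{proof}

\subsection{Optimal similarity constants}

To turn the function $\mu$ into a representation, we use the grading of a free operator algebra, following Pisier \cite{Pi99}.

\begin{Theorem}[Similarity theorem II]\label{main2}
Let $G$ be an infinite locally compact group and let $t\ge1$. Then $\Phi_G(t)=t^2$ if $G$ is QSIN, and $\Phi_G(t)=t^3$ otherwise.
\end{Theorem}
\begin{proof}
Let $d$ be as in Proposition \ref{notnorming}. By Theorem \ref{main1}, we only need to show that $\Phi_G(t)\ge t^d$. Fix $\eps>0$, take $\mu$ as in Proposition \ref{notnorming}, and let $E$ be its support.

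Let $\mathcal{T}=\bigoplus_{k\ge0}A(G)^{\otimes k}$ be the algebraic tensor algebra. For a matrix $x$ over $\mathcal{T}$, put $\|x\|=\sup_\theta\|\theta(x)\|$, where $\theta$ runs over the unital representations of $\mathcal{T}$ on Hilbert spaces that are completely contractive on $A(G)$. Separation and completion give a unital operator algebra $\mcO$ and a complete contraction $\iota:A(G)\to\mcO$. For $|z|\le1$, there is a contractive unital homomorphism
$$q_z:\mcO\to C(E),\qquad q_z(\iota(u))=zu|_E.$$

Let $x\in\mathcal{T}$, with homogeneous components $x_k$. Multiplying $\theta|_{A(G)}$ by unimodular scalars and averaging, we find $\|x_k\|\le\|x\|$. We claim that
\begin{equation}\label{lowdegree}
\Big|\int q_1(x_k)\mu\Big|\le\eps\|x\|,\qquad0\le k<d.
\end{equation}
For $k=0,1$ this holds because $\mcB_1$ contains the constant function $1$ and the unit ball of $A(G)$. Suppose that $k=2$ and $d=3$. Given complete contractions $\theta_1,\theta_2:A(G)\to B(\mcK)$, the map $u\mapsto\theta_1(u)\otimes e_{12}+\theta_2(u)\otimes e_{23}$ is completely contractive. By the representation theorem for the Haagerup tensor norm (see \cite{ER00}), it follows that $\|x_2\|_h\le\|x_2\|$. For any $r>\|x\|$, we can therefore write $x_2=r\sum_iu_i\otimes v_i$ with a contractive row $(u_i)$ and a contractive column $(v_i)$ over $A(G)$. By \eqref{ball}, we have $\sum_iu_iv_i\in\mcB_2$, and \eqref{lowdegree} follows.

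The polynomial $f(z)=\int q_z(x)\mu=\sum_kz^k\int q_1(x_k)\mu$ is bounded by $\|x\|$ on the unit disc. Subtracting its first $d$ terms and applying the Schwarz lemma, we obtain
\begin{equation}\label{Schwarz}
\Big|\int q_{1/t}(x)\mu\Big|\le\big((1+3\eps)t^{-d}+3\eps\big)\|x\|.
\end{equation}
By continuity, this holds for all $x\in\mcO$.

Put $I=\ker q_{1/t}$. By the Blecher--Ruan--Sinclair theorem \cite{BRS90}, the quotient $\mcO/I$ has a unital completely isometric representation on a Hilbert space. Define
$$\pi:A(G)\to\mcO/I:u\mapsto t\,\iota(u)+I.$$
Since $q_{1/t}(t\,\iota(u))=u|_E$, the map $\pi$ is a homomorphism, and $\pi(u)=1$ whenever $u=1$ on $E$. Thus $\pi$ is non-degenerate, and clearly $\|\pi\|_{\cb}\le t$.

Choose $u\in A(G)$ with $\|u\|_\infty\le1$ and $|\int u\mu|\ge1-\eps$. Applying \eqref{Schwarz} to all $x\in t\,\iota(u)+I$ and using \eqref{trivialbound}, we find
$$\Phi_G(t)\ge\Sim(\pi)\ge\|\pi(u)\|\ge\frac{1-\eps}{(1+3\eps)t^{-d}+3\eps}.$$
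It remains to let $\eps\to0$.
\end{proof}

\section{Operator biflatness of \texorpdfstring{$A(G)$}{A(G)}}

For $u\in A(G)$, let $m_u:\mcL(G)\to\mcL(G)$ be the adjoint of multiplication by $u$, so that $m_u(\lambda_g)=u(g)\lambda_g$. It is unital and completely positive when $u$ is a state. The adjoint of the multiplication of $A(G)$ is the normal $*$-homomorphism $\Gamma:\mcL(G)\to\mcL(G)\bar\otimes\mcL(G)$ with $\Gamma(\lambda_g)=\lambda_g\otimes\lambda_g$.

The algebra $A(G)$ is \emph{operator biflat} if $\Gamma$ has a completely bounded left inverse $\Psi$ that is an $A(G)$-bimodule map, which means that
\begin{equation}\label{bimodule}
\Psi\circ(m_u\otimes\id)=m_u\circ\Psi=\Psi\circ(\id\otimes m_u),\qquad u\in A(G).
\end{equation}
It is \emph{operator $1$-biflat} if $\Psi$ can be chosen completely contractive. The latter holds for every QSIN group \cite{RX97,ARS04,CT17}. We now prove the converse, with no restriction on $\|\Psi\|_{\cb}$.

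\begin{Theorem}\label{main3}
If $A(G)$ is operator biflat, then $G$ is QSIN.
\end{Theorem}
\begin{proof}
Let $\Psi$ be as above and put $C=\|\Psi\|_{\cb}$. Fix $g\in G$ and $x\in\mcL(G)$, and write $y=\Psi(\lambda_gx\otimes\lambda_g)$. By \eqref{bimodule}, we have $m_u(y)=u(g)y$ for all $u\in A(G)$. This gives $u(g)\langle y,v\rangle=\langle y,uv\rangle=v(g)\langle y,u\rangle$ for all $u,v\in A(G)$, so $y$ is a multiple of $\lambda_g$. We may thus define a functional $f_g$ on $\mcL(G)$ by
$$\Psi(\lambda_gx\otimes\lambda_g)=f_g(x)\lambda_g.$$
Since $\Psi\circ\Gamma=\id$, we have $f_g(1)=1$. If $u\in A(G)$ and $v=u(g^{-1}\,\cdot)$, then $\lambda_gm_u(x)=m_v(\lambda_gx)$. Using \eqref{bimodule} again, we find
\begin{equation}\label{invariant}
f_g\circ m_u=u(e)f_g.
\end{equation}

By the factorization theorem for completely bounded maps, $\Psi=T_1^*\theta(-)T_2$ for a unital $*$-representation $\theta$ and operators with $\|T_1\|\|T_2\|=C$. Fix a unit vector $\xi\in L^2(G)$. The vectors $T_i\xi$ are non-zero, since $\langle T_1\xi,T_2\xi\rangle=1$. Let $\omega_1$ and $\omega$ be the states on $\mcL(G)$ given by the normalizations of $T_1\xi$ and $T_2\xi$ in the representation $x\mapsto\theta(x\otimes1)$. We have
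$$\lambda_gx\otimes\lambda_g=(\lambda_g\otimes\lambda_g)(x\otimes1)=(\beta_g(x)\otimes1)(\lambda_g\otimes\lambda_g).$$
Applying $\Psi(\lambda_gx\otimes\lambda_g)$ and its adjoint to $\xi$, we obtain
\begin{equation}\label{domination}
|f_g(x)|\le C\,\omega(x^*x)^{1/2},\qquad|f_g(x)|\le C\,\omega_1(\beta_g(xx^*))^{1/2}.
\end{equation}

Let $V$ be a neighbourhood, pick $u\in\mcS_V$ and put $\omega_2=\omega\circ m_u$. The state $\omega$ is a weak$^*$-limit of normal states $\omega_i'$, and $\omega_i'\circ m_u=\omega_i'u\in\mcS_V$ by \eqref{twist}. So $\omega_2$ lies in the weak$^*$-closure of $\mcS_V$. By \eqref{invariant}, \eqref{domination} and the Kadison--Schwarz inequality,
$$|f_g(x)|=|f_g(m_u(x))|\le C\,\omega_2(x^*x)^{1/2}.$$
Hence, for every projection $q\in\mcL(G)$,
$$1=f_g(q)+f_g(1-q)\le C\big(\omega_1(\beta_g(q))^{1/2}+\omega_2(1-q)^{1/2}\big).$$
By \eqref{overlap}, we get $\ov(\omega_1\circ\beta_g,\omega_2)\ge1/(2C^2)$ for all $g\in G$. Proposition \ref{criterion} now shows that $G$ is QSIN.
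\end{proof}

Combining Theorems \ref{main1}, \ref{main2} and \ref{main3}, we arrive at the following characterization.

\begin{Cor}
For a locally compact group $G$, the following are equivalent:
\begin{enumerate}
\item $G$ is QSIN.
\item $\Phi_G(t)\le t^2$ for all $t\ge1$.
\item $\Phi_G(t)<t^3$ for some $t>1$.
\item $A(G)$ is operator $1$-biflat.
\item $A(G)$ is operator biflat.
\end{enumerate}
\end{Cor}

\end{document}
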